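\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spec}{\operatorname{Spec}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\pagestyle{plain}
\title{Relations among Factorizations of Birational Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any two factorizations of a birational map of smooth
complex projective varieties into blowups and blowdowns with smooth
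centers are connected by repeated use of one relation of length six.
This gives a presentation of the groupoid of birational maps in every
dimension. On the way we show that Hu's GIT factorization for projective
varieties with finite quotient singularities is unique up to the
relations given by actions of a two-dimensional torus.
\end{abstract}
\maketitle

\section{Statements of Results}

We work over $\C$ and fix a finitely generated field $K$. A \emph{model}
is a normal projective variety whose function field is identified with
$K$. Morphisms of models are the identity on $K$. We call a variety
\emph{mild} if it has at worst finite quotient singularities. Hu
\cite{Hu} proved that any two mild models are joined by GIT
wall-crossings. We determine how two factorizations can differ, first for
wall-crossings and then for ordinary blowups.

Let $T=(\C^*)^r$. A \emph{$T$-model} is a mild projective $T$-variety $M$
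with function field $K(s_1,\dots,s_r)$, where $T$ scales the $s_i$,
together with an ample linearized line bundle. The rational characters
$\theta$ with nonempty GIT quotient $M_\theta$ fill a polytope. For
$\theta$ in its interior $M_\theta$ is a model, and it is mild if
$\theta$ lies in a chamber. Take a rational polygonal path in the
interior which lies in chambers except at finitely many intermediate
points $\theta$. It gives a \emph{chain} of \emph{steps}
$M_{\theta^-}\to M_\theta\leftarrow M_{\theta^+}$.

A \emph{GIT factorization} is a concatenation of chains with $r=1$, each
running between two chambers where $\C^*$ acts freely on the stable
locus. The factorizations of \cite{Hu} are of this kind. An
\emph{elementary cycle} is the chain, for $r=2$, of a closed path which
meets only chambers and walls adjacent to one interior point.

\begin{thm}\label{thm:GIT}
Let $X$ and $Y$ be birational projective varieties with at worst finite
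quotient singularities.
\begin{enumerate}
\item There is a GIT factorization from $X$ to $Y$. It is unique up to
inserting and deleting elementary cycles, steps with equal ends, and
steps followed by their reverses.
\item The varieties in an elementary cycle are GIT quotients of one
smooth projective $(\GL_n\times(\C^*)^2)$-variety, for linearizations
that differ only by characters of $(\C^*)^2$.
\end{enumerate}
\end{thm}

Elementary cycles can have any length and any weights. Our main result is
that for ordinary blowups one relation suffices.

Let $X$ be a smooth model, and let $Z,W\subsetneq X$ be smooth closed
subschemes whose scheme-theoretic intersection is smooth. Centers may be
disconnected, empty or divisorial. Let $X_Z=\Bl_ZX$, and let $X_{ZW}$ be
its blowup along the strict transform of $W$. Let $\widehat X$ be the
blowup of $X_{ZW}$ along the strict transform of the preimage of
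$Z\cap W$ in $X_Z$. All three centers are smooth, and $\widehat X$ is
symmetric in $Z$ and $W$ (see \S\ref{sec:heights}). We get the
\emph{hexagon}
\[
X\leftarrow X_Z\leftarrow X_{ZW}\leftarrow\widehat X
\to X_{WZ}\to X_W\to X .
\]
If $Z$ and $W$ are disjoint, transversal or nested, it degenerates to a
square. For $W=Z\sqcup Z'$ it says that a center may be blown up one
component at a time.

A \emph{path} is a sequence of smooth models in which consecutive terms
are joined by an \emph{edge}, that is, a blowup with smooth center in
either direction. Two paths are \emph{equivalent} if they differ by
inserting and deleting hexagons, repeated terms, and edges followed by
their reverses.

\begin{thm}\label{thm:hex}
Any two paths between the same two smooth projective models are
equivalent.
\end{thm}

Thus the groupoid of birational maps of smooth projective varieties is
generated by isomorphisms and smooth blowups, and apart from
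compatibility with isomorphisms the hexagon is the only relation. The
proof needs the toric form of the statement, in which all centers are
torus invariant.

\begin{thm}\label{thm:toric}
Let $\Sigma$ be a smooth fan. Every closed path of smooth star
subdivisions among the smooth projective subdivisions of $\Sigma$ is
trivial modulo hexagons of such subdivisions.
\end{thm}

Weak factorization is due to Morelli \cite{Mo} and W{\l}odarczyk
\cite{W1} for toric varieties, and to \cite{AKMW,W3} in general. It was
made functorial in \cite{AT} and extended to Deligne--Mumford stacks in
\cite{Ha,BR}. These are existence theorems. For surfaces, Theorem
\ref{thm:hex} follows from the classical structure of birational
morphisms; compare the cube complex of \cite{LU}. To our knowledge,
Theorems \ref{thm:hex} and \ref{thm:toric} are new in every dimension at
least three. The toric hexagon is the commutation rule A that Da Silva
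and Karu \cite{DK} studied as an approach to strong factorization. That
conjecture is known in dimension three \cite{TZ} and in weighted toric
form \cite{AP}. We neither use nor prove it. We also do not reduce the
weighted relations of Theorem \ref{thm:GIT} to relations of bounded
length.

Several ideas are borrowed. Cobordisms and their GIT form come from
\cite{Mo,W2,HK,Hu}. Reading relations from a planar chamber decomposition
follows the work on the Sarkisov program in \cite{Ka,BLZ}. In
\S\ref{sec:toric} we carry out the edge subdivisions of De Concini and
Procesi \cite{DP} in two-parameter families; our safe sets are Morelli's
codefinite faces. Section \ref{sec:local} is a form of torification
\cite{AdJ,AKMW}, and detects monomial ideals by derivations as in
\cite{ATW}.

\section{Proof of Theorem \ref{thm:GIT}}\label{sec:GIT}

We use the standard facts on variation of torus quotients \cite{DH,Th}.
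The first lemma is the construction of \cite[\S2]{Hu}. It proves part (2)
of the theorem.

\begin{lem}\label{lem:partial}
Let $M_0$ be a projective $T$-variety with an ample linearized bundle
$L$, and let $U\ne\emptyset$ be a mild invariant open subset. There is an
equivariant projective birational morphism $M\to M_0$, an isomorphism
over $U$, such that $M$ is the geometric GIT quotient by $\GL_n$ of a
smooth projective $(\GL_n\times T)$-variety. In particular $M$ is mild.
If $U=M_0$, the induced polarization is a power of $L$.
\end{lem}

\begin{proof}
The frame bundle $F$ of the canonical orbifold of $U$ is a smooth
$(\GL_n\times T)$-variety, affine over $U$, with geometric quotient $U$
(see \cite{EHKV}). Extend an equivariant coherent sheaf of generators of
its algebra of functions to a sheaf $\mathcal E$ on $M_0$. Let
$\overline F$ be the closure of $F$ in $\PP(\mathcal E\oplus\cO)$,
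polarized by $\cO(1)\otimes L^k$ with $k\gg0$. Its $\GL_n$-quotient is
projective over $M_0$. Over $U$ its semistable locus is $F$ and consists
of stable points. Now resolve $\overline F$ equivariantly and perform
Kirwan's blowups \cite{Ki}, which are $T$-equivariant. By \cite{Re} these
operations do not change the semistable locus over $U$.
\end{proof}

Let $X,Y$ be mild models. A \emph{cobordism} from $X$ to $Y$ is a
projective $\C^*$-variety with function field $K(s)$ which contains $X$
and $Y$ as fixed divisors, its \emph{ends}, with invariant neighborhoods
that are line bundles of weights $1$ and $-1$. We do not ask that it be
mild elsewhere. If $X$ and $\Bl_IX$ are mild, then
\[
B(X,I)=\Bl_{(I,s)}(X\times\PP^1)
\]
is a cobordism from $\Bl_IX$ to $X$.

A polarized mild cobordism $B$ gives a GIT factorization. Let $[B]$ be
its class modulo the moves in the theorem. We compose classes from left
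to right. Conversely, the chain of a $\C^*$-model $M$ between two
chambers with free action is, up to reversal, the chain of a mild
cobordism, namely a geometric quotient of $M\times\PP^1$ by $\C^*$. The
interior of a polygon is simply connected, so for $r=2$ the chain of
every closed polygonal path has trivial class.

\smallskip
\emph{Step 1: $[B]$ does not depend on the polarization.} After taking
powers, two polarizations lie in the interior of a segment joining ample
linearized bundles $L,L'$. Consider the $(\C^*)^2$-model
$\PP_B(L\oplus L')$. The two chains are those of two parallel segments
across its polygon. Their endpoints can be joined by paths along which
all quotients are $X$, respectively $Y$.

\smallskip
\emph{Step 2: rectangles.} Let $B$ be a cobordism from $X$ to $Y$. Let
$J$ be an invariant ideal, nonzero on both ends, such that $B'=\Bl_JB$ is
a cobordism. Put $M_0=\Bl_{(J,t)}(B\times\PP^1)$. It contains four
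\emph{sides}
\[
B,\qquad B',\qquad B(X,J\cO_X),\qquad B(Y,J\cO_Y),
\]
each a divisor fixed by one factor of $(\C^*)^2$. Near each of the four
corners where they meet, $M_0$ is a sum of two line bundles over a mild
model. Choose $M\to M_0$ by Lemma \ref{lem:partial}, an isomorphism near
the corners. The polygon of $M$ is a rectangle.

Let $E\subset M$ be the strict transform of a side, fixed by the factor
$\lambda$. Near $E$ we have $M=\Spec\bigoplus_{k\ge0}A_k$, graded by
$\lambda$, with $E=\Spec A_0$. Since $E$ is $\Q$-Cartier, the birational
map $\Proj\bigoplus A_k\to E$ is finite, hence an isomorphism. So $E$ is
a geometric $\lambda$-quotient of $M$, and is a mild cobordism. A segment
close and parallel to the corresponding edge of the rectangle has class
$[E]$. Hence the product of the four classes around the rectangle is
trivial.

\smallskip
\emph{Step 3: arbitrary cobordisms.} Put $[B]=[\widetilde B]$, where
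$\widetilde B\to B$ is a mild equivariant modification which is an
isomorphism near the ends. Two choices are dominated by a third. So to
see that $[B]$ is well defined, it suffices to treat a morphism $B'\to B$
of mild cobordisms which is an isomorphism near the ends. As $B$ is
$\Q$-factorial, $B'$ is the blowup of an invariant ideal $J$ that is
trivial near the ends. Then $M_0$ is mild near all four sides, so we may
leave them unchanged. Two of them are $X\times\PP^1$ and $Y\times\PP^1$,
and so $[B']=[B]$.

Write $\langle X,I\rangle=[B(X,I)]$, omitting pullbacks of ideals from
the notation. Step 2 now says
\begin{equation}\label{eq:rect}
[B']\,\langle Y,J\rangle=\langle X,J\rangle\,[B].
\end{equation}

\emph{Step 4: morphisms.} Let $X''=\Bl_JX\to X'=\Bl_IX\to X$ be mild
models. For $B=B(X,I)$, equation \eqref{eq:rect} becomes
\begin{equation}\label{eq:square}
\langle X'',I\rangle\langle X,J\rangle
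=\langle X',J\rangle\langle X,I\rangle .
\end{equation}
We claim that $\langle X,I\rangle$ is trivial if $I$ is invertible. By
\eqref{eq:square} we may pass to a log resolution, so that $X$ is smooth
and $I=\cO(-\sum a_iD_i)$ has simple normal crossings. Starting from
$X\times\PP^1$, blow up $a_i$ times the copy of $D_i$ in the strict
transform of $X\times0$, for each $i$. This resolves $B(X,I)$ without
changing it near the ends. The fibers over $X$ are chains of rational
curves, so every quotient is $X$. This proves the claim.

By \eqref{eq:square}, the class $\langle X'\to X\rangle:=\langle
X,I\rangle$ therefore depends only on the morphism, and
\begin{equation}\label{eq:functor}
\langle X''\to X\rangle=\langle X''\to X'\rangle\langle X'\to X\rangle .
\end{equation}

\emph{Step 5: conclusion.} Finitely many models are always dominated by a
smooth one. So \eqref{eq:functor} gives a distinguished class between any
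two mild models, and these classes are closed under composition. Given a
mild cobordism $B$ from $X$ to $Y$, choose a smooth cobordism $B'$
dominating both $B$ and $X\times\PP^1$. Applying \eqref{eq:rect} to these
two morphisms shows that $[B']$, and then $[B]$, is distinguished. This
proves Theorem \ref{thm:GIT}. \qed

\smallskip
If $X,X',X''$ are smooth, we may use equivariant resolution in place of
Lemma \ref{lem:partial}. Then \eqref{eq:functor} is obtained using only
\emph{smooth} $T$-models.

\section{Proof of Theorem \ref{thm:hex}}\label{sec:hex}

Let $Y$ be a model and $\fg$ a coherent sheaf of derivations of $\cO_Y$,
closed under brackets. If $\fg$ lifts to a smooth model $X\to Y$, it
generates a subsheaf $\fg_X\subset T_X$, again closed under brackets. We
call $X$ \emph{$\fg$-toric} if each closed point has regular parameters
$t_1,\dots,t_n$ with all $t_i\partial_i\in\fg_X$. Such parameters are
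\emph{adapted}. The word \emph{invariant} now refers to $\fg$.

\begin{thm}\label{thm:local}
Any two $\fg$-toric models are joined by a path of $\fg$-toric models,
each of which dominates one of the two. Every closed path of $\fg$-toric
models is equivalent to a constant path.
\end{thm}

We prove this in \S\ref{sec:local}.

\begin{lem}\label{lem:monomial}
Let $X$ be $\fg$-toric.
\begin{enumerate}
\item In adapted parameters every invariant ideal is monomial, and
$\fg_X=\bigoplus J_i\partial_i$ with monomial ideals $J_i\ni t_i$.
\item A model $f:X'\to X$ to which $\fg$ lifts is the blowup of an
invariant ideal. If $X'$ is smooth, it is $\fg$-toric.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), pass to the completion and decompose into eigenvectors of the
commuting operators $t_i\partial_i$. For (2), choose an effective
exceptional Cartier divisor $E$ with $-E$ relatively ample. Local flows
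of lifted vector fields preserve the exceptional locus. So $f_*\cO(-kE)$
is invariant, and its blowup is $X'$ for $k\gg0$. By (1), $f$ is locally
an \'etale pullback of a toric modification of $\C^n$. If $X'$ is smooth,
its toric coordinates, minus their values at a point, are adapted.
\end{proof}

Let $X^{\rm res}\to X$ be a resolution that commutes with smooth
morphisms \cite[Chapter 3]{Ko}. It is toric when $X$ is toric. Let $M$ be
a smooth $T$-model and $\theta$ an interior point of its polytope. Near a
closed orbit in $M^{ss}(\theta)$, choose eigenfunctions giving
coordinates along and normal to the orbit. By Luna's fundamental lemma
\cite{Lu}, they define a strongly \'etale map from a saturated Zariski
neighborhood to a smooth affine toric variety. Hence $M_\theta$ is
covered by Zariski open sets, \'etale over affine toric varieties, over
which all neighboring quotients $M_{\theta'}$ and all
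$M_{\theta'}^{\rm res}$ are pulled back from toric modifications. The
vector fields of the torus lift to all of these.

Given a step $X\to Y\leftarrow X'$ of $M$, let $\fg$ consist of the
derivations of $\cO_Y$ that lift to $X^{\rm res}$ and $X'^{\,\rm res}$.
Both resolutions are $\fg$-toric. Theorem \ref{thm:local} gives a class
of paths between them which depends only on the step. Reversed steps give
inverse classes, and a step with equal ends gives the trivial class.

Now take an elementary cycle around $\theta$ with steps
$X_i\to Y_i\leftarrow X_{i+1}$. Let $\fg_\theta$ consist of the
derivations on $M_\theta$ that lift to all $Y_i$ and all
$X_i^{\rm res}$. Each $X_i^{\rm res}$ is $\fg_\theta$-toric. Represent
each step by a path as in the first assertion of Theorem
\ref{thm:local}. Since $\fg_\theta$ pulls back into the sheaf $\fg$ of
the step, it lifts to every member of this path. By Lemma
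\ref{lem:monomial}(2) every member is $\fg_\theta$-toric. So the
elementary cycle gives the trivial class.

By the last remark of \S\ref{sec:GIT}, we have attached a class of paths
to every morphism of smooth models, compatibly with composition. Let $I$
be the ideal of a smooth center in $X$. Then $B(X,I)$ is smooth, and for
the standard polarization its chain is the single step
$\Bl_IX\to X\leftarrow X$. So the class attached to an edge is that edge.
Given a closed path, choose a smooth model dominating all its members.
Compatibility with composition shows that the path is trivial. \qed

\section{Heights on a Fan}\label{sec:heights}

We identify a cone of a smooth fan $A$ with its set $F$ of primitive
generators. Put $e_F=\sum_{x\in F}x$, and let $A^F$ be the star
subdivision at $e_F$. The hexagon for two cones $F,G$ reads as follows.
If they are disjoint, nested, or in no common cone, the subdivisions at
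$e_F$ and $e_G$ commute. Otherwise we subdivide at $e_F,e_G,e_{F\cup G}$
or at $e_G,e_F,e_{F\cup G}$. The \emph{third centers} are
$\{e_F\}\cup(G\setminus F)$ and $\{e_G\}\cup(F\setminus G)$. The two
results agree: inside a cone containing $F\cup G$, the minimal non-cones
of both are $F$, $G$, the two third centers, and
$\{e_{F\cup G}\}\cup(F\cap G)$. Since $Z$ and $W$ in \S1 are coordinate
subspaces in suitable local coordinates, this proves the symmetry of
$\widehat X$.

We use regular subdivisions as in \cite[Chapter 7]{GKZ}. Let $P$ be a
finite set of nonzero lattice points of $|\Sigma|$ containing the
generators of its rays. A \emph{height} is an element $h\in\R^P$. A
\emph{cell} of $h$ is a set $\{x\in P\cap\sigma: m(x)=h(x)\}$, where
$\sigma\in\Sigma$ and $m$ is a linear form with $m\le h$ on
$P\cap\sigma$. A vector is \emph{marked} if it lies in a cell. The cells
span the cones of a projective subdivision of $\Sigma$, and each cell
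consists of all marked vectors in its cone. We enlarge $P$ freely, giving
large heights to the new vectors.

A set of vectors is \emph{unimodular} if each linearly independent subset
is part of a lattice basis. Let $\Omega=\Omega(\Sigma)\subset\R^P$ be the
open set of heights with unimodular cells. A \emph{circuit} of
$h\in\Omega$ is a minimal dependent subset of a cell. We identify it with
its linear relation $c:P\to\{0,\pm1\}$, defined up to sign. Its two
\emph{sides} $c^{-1}(\pm1)$ are nonempty and have the same sum. So a cell
that contains one side contains the circuit.

For small $\eta$, the cells of $h+\eta$ depend only on the numbers
$c\cdot\eta$, where $c$ runs over the circuits of $h$. For generic $\eta$
they are the subsets of cells of $h$ that contain the $\eta$-heavier side
of no circuit. The heights whose circuits span a space of dimension $k$
form strata of codimension $k$. The open strata are convex and correspond
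to smooth projective subdivisions. We call the strata of codimension one
\emph{walls}.

A set $F$ is \emph{safe} for a collection of circuits if none of them has
two elements of $F$ on opposite sides.

\begin{lem}\label{lem:safe}
If $C$ is unimodular and $F\subset C$ is safe for the circuits in $C$,
then $C\cup\{e_F\}$ is unimodular.
\end{lem}

\begin{proof}
Let $B\cup\{e_F\}$ be a basis of the span of $C$, with $B\subset C$. The
primitive form $\varphi$ on this span that vanishes on $B$ takes the
values $0,\pm1$ on $C$. Two elements of $F$ with the same nonzero value
would lie on opposite sides of a circuit. So $\varphi(e_F)=\pm1$.
\end{proof}

\begin{lem}\label{lem:three}
If the circuits of $h\in\Omega$ span a plane, one of the following holds.
\begin{enumerate}
\item There are two circuits. If they meet, no cell contains both, and
neither contains a side of the other.
\item There are three circuits, with sum zero for suitable signs. Any two
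agree up to sign on their intersection.
\end{enumerate}
\end{lem}

\begin{proof}
Given three circuits, each omits a vector lying in another, and hence in
both others. So the coefficients of their linear dependence have equal
absolute values. Also $c+c'$ and $c-c'$ cannot both be circuits, so there
are at most three. Finally, a cell containing two circuits that meet
contains a third, obtained by eliminating a common vector.
\end{proof}

At a wall with sides $F,G$, the adjacent fans $A_\pm$ satisfy
$A_-^F=A_+^G$. We attach to the wall the path
$A_-\leftarrow A_-^F\to A_+$. An edge $A^F\to A$ is itself attached to a
wall, with sides $F$ and $\{e_F\}$.

\begin{prop}\label{prop:omega}
A closed path of smooth projective subdivisions of $\Sigma$ is trivial
modulo hexagons if and only if the corresponding loop is null-homotopic
in $\Omega$ for some $P$.
\end{prop}

\begin{proof}
Given a hexagon over $A$, start from a height for $A$ and lower the
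subdivision vectors until they are just marked. This height lies in
$\Omega$, by Lemma \ref{lem:safe} applied in turn to $F$, $G$ and, if
needed, $\{e_F\}\cup(G\setminus F)$. The hexagon is realized in a small
ball around it. This proves necessity.

For sufficiency, general position reduces us to a small loop around a
stratum of codimension two. Suppose first that no cell there contains two
circuits that meet. In each adjacent fan, one side of each circuit is a
cone. These sides are pairwise disjoint or in no common cone, so their
blowups commute. Blowing up all of them gives the same fan everywhere on
the loop, and the loop is trivial.

Otherwise one cell contains three circuits. By Lemma \ref{lem:three}
there are six disjoint \emph{blocks} $P_i,Q_i$ $(i=1,2,3)$, with
$P_i\cup Q_i\neq\emptyset$, such that the circuits have the sides
$P_i\cup Q_j$ and $P_j\cup Q_i$. The adjacent fans correspond to
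orderings of $\{1,2,3\}$. The heavier sides are the $P_j\cup Q_i$ with
$i$ before $j$.

Suppose a block is empty, say $Q_1$. Then no $P_i$ is empty. If a block
$B$ has at least two elements, blow it up in every fan of the loop in
which it is a cone. Each side contains $B$ or is disjoint from it. So
squares carry the loop to the loop given by the same rule with $\{e_B\}$
in place of $B$. We may thus assume that each block has at most one
element. If another $Q_i$ is empty, the loop now consists of at most one
edge and its reverse. If not, the vectors satisfy $p_2=p_1+q_2$ and
$p_3=p_1+q_3$, and the loop is the hexagon for $\{p_1,q_2\}$ and
$\{p_1,q_3\}$.

Suppose no block is empty. Lower $z=e_{P_1\cup Q_2}$ until it is just
marked. By Lemmas \ref{lem:safe} and \ref{lem:three} we get a stratum of
codimension three in $\Omega$. Its link is a $2$-sphere, so our loop is a
product of conjugates of loops around the other adjacent strata of
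codimension two. On such a stratum, a cell with three circuits contains
$z$ and omits a vector of some block. Its relations are those that vanish
on this vector. They include $z=e_{P_1\cup Q_2}$ or $z=e_{P_2\cup Q_1}$.
So it has a side with one element, hence an empty block, and we are in an
earlier case.
\end{proof}

\section{Proof of Theorem \ref{thm:toric}}\label{sec:toric}

We will realize a given loop as a linear section of a trivial loop in
higher dimension. To restrict the null-homotopy, we must cut a
two-parameter family of fans by hyperplanes without losing unimodularity.

Let $\ell$ be an integral linear form. A pair $\{x,y\}$ in a cell is
\emph{bad} if $\ell(x)\ell(y)<0$. Its \emph{weight} is
$|\ell(x)-\ell(y)|$.

\begin{prop}\label{prop:cut}
Let $S$ be a circle or a closed disc, and let $h:S\to\Omega$ have no bad
pairs over $\partial S$. After enlarging $P$, the map $h$ is homotopic in
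$\Omega$ to a map without bad pairs. Throughout the homotopy, each cone
over $t\in S$ lies in a cone of $h(t')$ for some $t'$ as close to $t$ as
we wish.
\end{prop}

\begin{proof}
We keep $h$ in general position by small perturbations, which only shrink
cells. So the circuits span a plane at finitely many \emph{special}
points, there is one circuit along some arcs and circles, and there are
none elsewhere.

\smallskip
\emph{Truncation.} Let $F$ be a subset of some cell and $z=e_F$. Let
$R\subset O\subset S$, with $R$ closed and $O$ open, and suppose that $F$
is safe for the circuits over $O$. Choose $\chi:S\to[0,1]$ supported in
$O$ and equal to $1$ on $R$. Lower $h(z)$ to
\[
\min\Big(h(z),\ \sum_{x\in F}h(x)+\varepsilon(1-2\chi)\Big).
\]
Now no cell over $R$ contains $F$. A circuit that does not contain $z$
was already a circuit over the same point. If a cell contains $z$ with
its lowered height, its linear form is within $\varepsilon$ of $h$ on
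$F$. So by compactness, for small $\varepsilon$ this cell lies in
$C\cup\{z\}$, where $C\supset F$ is an old cell over a nearby point of
$O$. By Lemma \ref{lem:safe} the homotopy stays in $\Omega$. Write $c_F$
for the relation $\sum_{x\in F}x-z=0$.

We will only truncate sets $F$ with $\min_F\ell<\ell(z)<\max_F\ell$. Then
a new bad pair $\{z,v\}$ is lighter than some old bad pair $\{x,v\}$ with
$x\in F$. So it suffices to remove one bad pair $\{u,w\}$ of maximal
weight by such truncations; induction on the maximal weight and the
number of pairs attaining it does the rest. Say $\ell(u)>0>\ell(w)$. The
argument is symmetric under $(u,w,\ell)\mapsto(w,u,-\ell)$.

Call a circuit $c$ with $c(u)=1$, $c(w)=-1$ an \emph{obstruction}. If
there is none, we truncate $\{u,w\}$ over all of $S$. It remains to
remove the obstructions. By maximality, no obstruction has just three
elements.

\smallskip
\emph{Candidates.} Since $\sum c(y)\ell(y)=0$, an obstruction $c$ has a
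\emph{candidate}, that is, a vector $y$ with $c(y)\ell(y)<0$. Put
$F_y=\{y,u\}$ if $\ell(y)<0$ and $F_y=\{y,w\}$ if $\ell(y)>0$. This is a
bad pair within one side of $c$. Consider the following condition on a
collection of circuits, each taken with both signs:
\begin{equation}\label{eq:star}
d(u)\ge0\ge d(w)\quad\text{for every circuit $d$ with } d(y)\ell(y)<0 .
\end{equation}
It implies that $F_y$ is safe, and that truncating $F_y$ creates no new
obstruction. To see the latter, say $F_y=\{y,u\}$. A new obstruction $d$
contains $z$ and $u$, hence not $y$. Then $d+d(z)c_{F_y}$ is an old
circuit. Its value at $u$ forces $d(z)=-1$. So it takes the value $-1$ at
both $y$ and $w$, contrary to \eqref{eq:star}.

Call a special point \emph{easy} if it has no obstruction, or if its
obstructions have a common candidate that satisfies \eqref{eq:star} for
the circuits at this point. By Lemma \ref{lem:three}(2), at a point with
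three circuits every candidate satisfies \eqref{eq:star}.

\smallskip
\emph{Step 1: points with two circuits.} Let a point that is not easy
have just two circuits $c,c'$, with $c$ an obstruction. They meet, so
Lemma \ref{lem:three}(1) applies. In a small disc around the point we
truncate a safe set $F$ contained in a side of one of them. Call that
circuit $d$ and the other $d'$. The circuits that can then occur are
$d,d',c_F$, and the circuits $\bar d,\bar d'$ obtained by cancelling
$d\cap F$ and $d'\cap F$ with $c_F$.

The pair $(d,d')$ no longer occurs. Whenever $z$ is marked and $F$ lies
in a cell, $c_F$ is a circuit; this is also the case where $d'$ and
$\bar d'$ occur together. So a new point with exactly two circuits either
involves $c_F$, or has the circuits $(\bar d,d')$ or $(\bar d,\bar d')$.
If $F$ is a pair, a point of the first kind is easy, because its two
circuits share at most one vector by Lemma \ref{lem:three}(1).

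Up to sign and symmetry, the \emph{type} $(c'(u),c'(w))$ is $(0,0)$,
$(1,0)$, $(1,1)$ or $(1,-1)$. Points of type $(0,0)$ are easy. We reduce
the other types in turn.

\emph{Type $(1,-1)$.} Choose $y$ with $(c+c')(y)\ell(y)<0$. If it lay in
both circuits the point would be easy, so say $y\in c\setminus c'$.
Truncate $F_y$. Then $\bar c$ and $\bar c'$ contain just one of $u,w$.
The new points that are not easy have type $(1,0)$ or three circuits.

\emph{Type $(1,1)$.} Let $H$ be the set of vectors that are on the side
of $c'$ containing $u,w$ and are not in $c$. It is nonempty. If
$\ell(p)\ne0$ for some $p\in H$, truncate whichever of $\{p,u\}$,
$\{p,w\}$ is bad. Again we are left with type $(1,0)$ or three circuits.
If $\ell$ vanishes on $H$, truncate $F=H\cup\{u,w\}$. No cell contains
both $F$ and $c$, since it would contain a side of $c'$. So $F$ is safe
for the circuits of the cells containing it, which is all that truncation
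needs, and $\bar c$ does not occur. The pair $(c,\bar c')$ has type
$(0,0)$. The pair $(c,c_F)$ is easy because $c\cap c_F=\{u,w\}$.

\emph{Type $(1,0)$.} Choose $y_0$ with $(c+c')(y_0)\ell(y_0)<0$. If
$y_0\in c$ the point would be easy, so $y_0\in c'\setminus c$. If
$\ell(y_0)<0$, truncate $\{y_0,u\}$; this leaves type $(0,0)$. Suppose
$\ell(y_0)>0$, so that $c'(y_0)=-1$. Let $y$ be a candidate of $c$. Since
\eqref{eq:star} fails, $c'(y)=-c(y)$.
\begin{itemize}
\item If $\ell(y)<0$, truncate $\{y,y_0\}\subset c'$. Then $\bar c'$
contains none of $y,y_0,w$. The pair $(c,\bar c')$ is easy by $y$, and
$(\bar c,\bar c')$ is easy by $y_0$.
\item If $\ell(y)>0$, truncate $\{y,w\}\subset c$. Then $\bar c$ contains
neither $w$ nor $y_0$. The pair $(\bar c,c')$ has no obstruction, and
$(\bar c,\bar c')$ is easy by $y_0$.
\end{itemize}
After finitely many truncations, every point with two circuits is easy.

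\smallskip
\emph{Step 2: points with three circuits.} If such a point is not easy,
it has two obstructions $c,c'$, with candidates $y\notin c'$ and
$y'\notin c$. Its third circuit is $c-c'$. Say $\ell(y)<0$, and truncate
$F=\{y,u\}$ in a small disc. No new obstruction appears. A new special
point involving $c$ has $z$ marked. So its circuits are $c$, $c_F$ and
$c-c_F$, and it is easy.

The other new special points are easy once we check \eqref{eq:star} for
$y'$. A circuit with $d(y')\ell(y')<0$ has the form $d=c'+ac+bc_F$. Then
$d(u)=1+d(y)\ge0$ and $d(w)=-1-a$. If $d(w)=1$, then $a=-2$, and the
support of $d$ strictly contains that of $c-c'$. This is impossible. Now
all special points are easy.

\smallskip
\emph{Step 3: arcs.} At each special point with an obstruction, truncate
the corresponding $F_y$ in a small disc. Obstructions now survive only on
disjoint compact arcs and circles, along each of which there was a single
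circuit $c$ before. Near a circle, truncate $F_y$ for any candidate $y$.
For an arc, let $y,y'$ be the candidates of $c$ used at its ends. The
circuits near the arc are among $c$, $c_{F_y}$, $c_{F_{y'}}$, and the two
circuits obtained from $c$ by cancelling $F_y$ or $F_{y'}$. For these
$y'$ satisfies \eqref{eq:star}. Truncating $F_{y'}$ along the whole arc
removes $c$ and creates no obstruction.
\end{proof}

We turn to the theorem. We may regard $\Sigma$ as a subfan of an orthant
in $N_\R$. Then monomial ideals on its toric variety $X(\Sigma)$ are
generated by global monomials. Let $\gamma$ be a closed path of smooth
projective subdivisions.

For each fan $A$ of $\gamma$, choose a monomial ideal $I_A$ with blowup
$X(A)$. For each edge $A^\tau\to A$, let $I_\tau$ be the ideal of its
center. Choose a monomial ideal on $X(\Sigma)$ with blowup $X(A^\tau)$
whose pullback to $X(A)$ is $I_\tau I_A^k$; this is possible for $k\gg0$.
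List all these ideals in their cyclic order along $\gamma$ as
$I_1,\dots,I_m$.

Monomial generators of the $I_i$ embed $X(\Sigma)$ as a graph in
$X(\Sigma)\times\prod\C^{k_i}=X(\Delta_0)$. This embeds $N_\R$ as a
subspace with $\Delta_0\cap N_\R=\Sigma$. Let $F_i$ be the cone of the
factor $\C^{k_i}$. The $F_i$ are disjoint, so the closed path
\begin{equation}\label{eq:ambient}
\Delta_0^{F_1}\leftarrow\Delta_0^{F_1F_2}\to\Delta_0^{F_2}
\leftarrow\Delta_0^{F_2F_3}\to\cdots
\end{equation}
is a product of squares.

We consider smooth projective subdivisions $\Delta$ of $\Delta_0$ on
which the strict transform $X$ of the graph is smooth. The fan of $X$ is
the \emph{trace} $A=\Delta\cap N_\R$. An edge $\Delta^F\to\Delta$ is
\emph{admissible} if
\[
I_F\cO_X=\cO_X(-\alpha)\,I_\tau ,
\]
where $\alpha$ is an effective toric divisor, and either $\tau$ is a cone
of $A$ with $|\tau|\ge2$, or $\tau=\emptyset$ and $I_\tau=\cO_X$. Its
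trace is $A^\tau\to A$, or the identity. The edges of \eqref{eq:ambient}
are admissible, and its trace is $\gamma$.

\begin{lem}\label{lem:extract}
A closed path of admissible edges is equivalent to a conjugate of one in
which each fan contains its trace as a subfan. The traces of the two
paths are equivalent.
\end{lem}

\begin{proof}
For a ray $v$ of $A$, let $G(v)$ be the smallest cone of $\Delta$
containing it, and write $v=\sum_{x\in G(v)}n_xx$. Put
$\delta(\Delta)=\sum_v(\sum_xn_x-1)$. Then $\delta=0$ exactly when $A$ is
a subfan of $\Delta$.

Cover $X$ by the charts of the smallest cones of $\Delta$ containing the
cones of $A$. As $X$ is embedded, its coordinate $x_v$ in such a chart
is, up to a unit, the restriction of an ambient coordinate $y_v$. Hence
$I_{G(v)}\cO_X=\cO_X(-D_v)$, where $D_v$ is the divisor of $v$. An edge
with $|F|\ge2$ and $\tau=\emptyset$ lowers $\delta$ if $\alpha\ne0$, and
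preserves it if $\alpha=0$. If $\delta>0$, then some $|G(v)|\ge2$. For
each such $\Delta$ fix one such $v$. Blowing up the fixed cones
repeatedly gives a path from $\Delta$ to a fan with $\delta=0$.

Call an admissible edge \emph{good} if, composed with these paths at its
two ends, it is equivalent to an admissible path with $\delta=0$ and
equivalent trace. We must show that every admissible edge is good. We use
the hexagon for $F$ and $G=G(v)$ in two situations.
\begin{enumerate}
\item[(a)] $D_v$ occurs in $\alpha$. Then $F\subset G$ and we have a
square. The edge over $\Delta^F$ has trivial trace. The edge over
$\Delta^G$ has the data $(\alpha-D_v,\tau)$.
\item[(b)] $D_v$ does not occur in $\alpha$, and $v\notin\tau$. Then
$y_v\in G\setminus F$ in each of our charts that contains $F\cup G$. So
the transforms of $F$ and $G$ induce the same ideals on the graph as
before. After the blowup of $G$ the divisor $y_v=0$ misses the graph.
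Hence so does one third center, and therefore also the other.
\end{enumerate}

First let $\tau=\emptyset$, and use induction on $\delta(\Delta)$. The
case $\delta=0$ is clear. Otherwise take the fixed $v$. If $\alpha\neq0$,
the remaining edges of the hexagon have trivial trace and lie over fans
with smaller $\delta$. If $\alpha=0$, the same holds except for the edge
$G$ over $\Delta^F$, which is good by the case just treated.

Now let $|\tau|\ge2$, and use induction again. If $\delta=0$, then
$F=\tau$ and the edge is good. If $\alpha\ne0$, use (a). If $\alpha=0$,
take $v$ with $|G|\ge2$, and use (b) if $v\notin\tau$. If $v\in\tau$,
then $H=F\cup G$ is a cone with $I_H\cO_X=I_\tau$. The two upper edges of
the square for $F\subset H$ have trivial trace, so we may replace $F$ by
$H$. The square for $G\subset H$ then replaces $H$ by edges with trivial
trace and an admissible edge over $\Delta^G$.
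\end{proof}

Apply the lemma to \eqref{eq:ambient}. By Proposition \ref{prop:omega} we
get a null-homotopic loop in $\Omega(\Delta_0)$. It lies in the open set
$\Omega'$ of heights all of whose cones meet $N_\R$ in a face.
Restriction of heights maps $\Omega'$ to $\Omega(\Sigma)$, and takes this
loop to the loop of a path equivalent to $\gamma$.

Write $N_\R=\{\ell_1=\dots=\ell_q=0\}$. Apply Proposition \ref{prop:cut}
to the loop for $\ell_1,\dots,\ell_q$ in turn. The cones are only
refined, so the homotopy stays in $\Omega'$ and earlier cuts are kept.
Now fill the loop with a disc in $\Omega(\Delta_0)$ and apply the
proposition to the disc in the same way. The new disc lies in $\Omega'$,
and its boundary has moved within $\Omega'$. Restricting it to
$\Omega(\Sigma)$ and using Proposition \ref{prop:omega}, we see that
$\gamma$ is trivial. This proves Theorem \ref{thm:toric}. \qed

\smallskip
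Let $D$ be a simple normal crossings divisor on a smooth model $X$. A
\emph{toroidal modification} is a smooth model obtained by blowing up an
ideal that is locally monomial in the equations of $D$. Its boundary is
the preimage of $D$. An edge is \emph{toroidal} if its center is locally
an intersection of boundary components. Toroidal weak factorization
(\cite{Mo,W1}, in the form given in \cite[\S1]{AKMW}) says that two
toroidal modifications of $X$ are joined by a toroidal path, each member
of which dominates one of the two.

\begin{cor}\label{cor:toroidal}
Every closed toroidal path is equivalent to a constant path.
\end{cor}

\begin{proof}
Let $\Sigma(X)$ be the smooth fan whose cones are the sets of boundary
components with nonempty intersection. Its subdivisions, edges and
hexagons pull back to $X$. Call $X$ \emph{simple} if all these
intersections are connected. Then every toroidal modification $X'$ is
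such a pullback and is simple. Theorem \ref{thm:toric} gives a unique
class of toroidal paths over $X$ from $X'$ to $X$. These classes are
compatible with composition. Passing to a common modification, we see
that closed toroidal paths of simple models are trivial.

For any $X$, a path from $\Sigma(X)$ to a refinement of its barycentric
subdivision joins $X$ to a simple model. By Theorem \ref{thm:toric} it is
unique up to paths of simple models. These choices are compatible with an
edge $X'\to X$ pulled back from $\Sigma(X)^F\to\Sigma(X)$, since
subdivisions of $\Sigma(X)^F$ pull back to $\Sigma(X')$. Finally, a
connected center $C$ is part of a full intersection $C\sqcup C'$, and
$C'$ is a full intersection on $X_C$. So every toroidal edge is a product
of pulled back edges and their reverses.
\end{proof}

\section{Proof of Theorem \ref{thm:local}}\label{sec:local}

In this section all models are $\fg$-toric. We discard divisorial
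components of centers. Then all centers are invariant, so by Lemma
\ref{lem:monomial} any two of them give a hexagon of $\fg$-toric models.

Let $D\subset X$ be the union of the invariant prime divisors. It has
simple normal crossings. There are three kinds of adapted parameters:
those with $J_i=(t_i)$, which define $D$ and are written $u_i$; those
with $J_i=\cO$; and the others, written $x_j$ with $j\in S$. Invariant
ideals are generated by monomials in the $u_i$ and $x_j$. We have
\[
Q:=T_X(-\log D)/\fg_X=\bigoplus_{j\in S}\cO/J_j .
\]
The \emph{rank} of $X$ is the maximum of $|S|$ over its points. On a
model over $X$, the parameters of the third kind are strict transforms of
some $x_j$, so the rank cannot increase. The sheaf $Q$ pulls back under
toroidal modifications. In rank zero all edges are toroidal. We will
lower the rank along a given closed path.

\smallskip
\emph{Horizontal subvarieties.} Call a proper invariant irreducible
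subvariety \emph{horizontal} if it is not in $D$. Locally it is
$V(x_{S'})$ with $S'\subset S$. Let $k$ be the largest codimension of a
horizontal subvariety in the models of a closed path. In each model $X$,
those of codimension $k$ are disjoint; let $\Lambda$ be their union. For
an edge $X_C\to X$, the horizontal subvarieties of $X_C$ are strict
transforms of those of $X$. So the hexagons for $C$ and $\Lambda$ replace
the closed path by one with smaller $k$. The same blowups remove the
horizontal subvarieties of a single model.

Let $\cX_s$ be the graph of models of rank at most $s$ with no horizontal
subvariety. It contains every model that dominates one of its members.

\smallskip
\emph{Dissolution.} Call an invariant subscheme $W$ \emph{principal} if
it is locally the intersection of an effective divisor supported on $D$
with a smooth subvariety transversal to the strata of $D$. In adapted
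parameters its ideal is $(x_{S'},u^\phi)$. Its irreducible components are
smooth, locally $V(x_{S'},u_i)$. Let $|W|$ be the sum of their
multiplicities. Blow up one component, and divide the pullback of $I_W$
by the exceptional ideal. The resulting \emph{residual} subscheme is
principal. The strict transform of $V(x_{S'})$ is isomorphic to
$V(x_{S'})$, and on it one multiplicity has dropped by one. After $|W|$
such blowups the residual is empty. We call this path a
\emph{dissolution} of $W$.

\begin{lem}\label{lem:dissolve}
\begin{enumerate}
\item Up to equivalence, two dissolutions of $W$ differ by a toroidal
path between their last terms.
\item The same holds for a dissolution of $W$ and a toroidal blowup of
$X$ followed by a dissolution of the preimage of $W$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Use induction on $|W|$. Suppose the first centers differ. Where they
meet, they are $(x_{S'},u_1)$ and $(x_{S'},u_2)$. The third centers of
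their hexagon are $(e_1,u_2)$ and $(e_2,u_1)$, where $e_i$ is the
exceptional coordinate. These are toroidal and miss the residuals. The
two residuals pull back to the same subscheme of $\widehat X$, and its
dissolution commutes with the two toroidal edges.

(2) Let $H$ be the center, which we may assume connected. Use induction
on the total multiplicity of the components of $W$ that meet $H$. If
there are none, the blowups commute. Otherwise, by (1), start with a
component $C=V(x_{S'},u)$ that meets $H$, and take the hexagon for $C$
and $H$. Over $X_H$ its edges dissolve the preimage of $C$. Over $X_C$
they are toroidal, with centers the strict transform $H'$ of $H$ and,
only if $H\subset\{u=0\}$, a third center $H''$ lying over $C$. The two
residuals agree on $\widehat X$.

The induction hypothesis applies to $H'$ and the residual $W'$ on $X_C$.
If $H\subset\{u=0\}$, then $H'$ misses $W'$ over $C$. So the new
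components created by blowing up $H'$ miss $H''$, and the induction
hypothesis applies to each component of $H''$ as well.
\end{proof}

\emph{Lowering the rank.} Let $X\in\cX_s$ with $s\ge1$. Let $Z(X)$ be the
locus where $|S|=s$, with the scheme structure given by the Fitting ideal
of $Q$. It is invariant, with ideal $\sum_{j\in S}J_j=(x_S)+\fm$, where
$\fm$ is monomial in the $u_i$. We have $\fm\ne0$, as there is no
horizontal subvariety.

For $S'\subset S$, write $\fm=\fm_1+\fm_2$, where $\fm_1$ and $\fm_2$ are
the sums of the $J_j$ modulo $(x_S)$ over $S'$ and over $S\setminus S'$.
Blow up a center $V(x_{S'},u)$. Points with $|S|=s$ remain only on the
strict transform of $V(x_S)$. There $x_j'=x_j/u$ and
$\partial_j=u^{-1}\partial_j'$ for $j\in S'$. So $\fm$ is replaced by
\begin{equation}\label{eq:transform}
u^{-1}\fm_1+\fm_2 .
\end{equation}

Finitely many divisors supported on $D$ become locally totally ordered
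after toroidal blowups: cut $\Sigma(X)$ by their differences \cite{DP}.
So toroidal blowups make $Z(X)$ principal. By \eqref{eq:transform} with
$S'=S$, dissolving it then leads to $\cX_{s-1}$. We call such a path a
\emph{reduction} of $X$.

\smallskip
\emph{Existence of paths.} Given two models, blow them up to models
$X_1,X_2\in\cX_0$. The sheaf $\fg$ lifts to the normalized graph of
$X_1\dashrightarrow X_2$. By Lemma \ref{lem:monomial}, the graph is the
blowup of an ideal monomial in the boundary on each $X_i$. A toroidal
resolution of it is a toroidal modification of both. Toroidal weak
factorization gives the first assertion of the theorem. In particular
each $\cX_s$ is connected.

\smallskip
\emph{Closed paths.} We show by induction on $s$ that closed paths in
$\cX_s$ are trivial. The case $s=0$ is Corollary \ref{cor:toroidal}. Let
$s\ge1$.

Two toroidal modifications of $X$ with principal $Z$ are joined by a
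toroidal path along which $Z$ is principal. So by Lemma
\ref{lem:dissolve}, Corollary \ref{cor:toroidal} and induction,
reductions give a well defined class of paths from each $X\in\cX_s$ to a
fixed model in $\cX_{s-1}$. Call an edge \emph{good} if it is compatible
with these classes. Toroidal edges are good. If $Z(X)$ is principal, the
blowup of one of its components is good. So is a blowup whose center
misses $Z(X)$, since it commutes with the dissolution. We must show that
every edge $X_C\to X$ is good, and we may assume that $C$ is connected.

\smallskip
\emph{Step 1: we may assume that $C$ is principal.} Locally
$C=V(x_{S'},u_I)$ with $I\ne\emptyset$. Let $H\supset C$ be the closed
stratum $V(u_I)$. The square for $C\subset H$ has two toroidal edges. Its
fourth edge has the principal center $V(x_{S'},e)$ on $X_H$.

\smallskip
\emph{Step 2: we may also assume that $Z(X)$ and $Z(X_C)$ are principal.}
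By Lemma \ref{lem:dissolve} we may perform toroidal blowups on $X$, and
replace the edge by any dissolution of the preimage $W=V(x_{S'},u^\phi)$
of $C$. We arrange that $Z$ is principal at every stage of the
dissolution.

First make each of $\fm_1,\fm_2$ locally principal or zero. If one of
them is zero there is nothing more to do. Otherwise let $\fm_1=(u^a)$ and
$\fm_2=(u^b)$. Once a part $\psi\le\phi$ has been dissolved,
$\fm=(u^{a-\psi},u^b)$ by \eqref{eq:transform}. So we need $\psi$ to be
locally comparable with $a-b$.

Take a finite set of divisors supported on $D$ that contains $0$, $\phi$
and all the local expressions $a-b$. Make it locally totally ordered by
toroidal blowups. Sorting the coefficients along each component of $D$
gives divisors $L_1\le L_2\le\cdots$, which are locally the members of
this set in increasing order. Dissolve $W$ so that $\psi$ passes through
each $\min(\phi,\max(0,L_i))$. Then $\psi$ is always locally comparable
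with $a-b$.

\smallskip
\emph{Step 3: induction on $|Z(X)|+|Z(X_C)|$.} If $Z(X)$ is empty, the
edge lies in $\cX_{s-1}$. Otherwise let $\Gamma$ be a component of
$Z(X)$. The edge $X_\Gamma\to X$ is good. At a common point we have
$C=V(x_{S'},u)$ and $\Gamma=V(x_S,u')$ with $S'\subset S$.

Suppose $\Gamma\not\subset C$, so that $u\ne u'$. Take the hexagon for
$C$ and $\Gamma$. The strict transform of $\Gamma$ is a component of
$Z(X_C)$, so $X_{C\Gamma}\to X_C$ is good. The third centers lie over
$C\cap\Gamma$, in the strict transforms of $u'=0$ and $u=0$. Hence they
miss the strict transform of $V(x_S)$, and with it $Z$. It follows that
$Z(X_{\Gamma C})$ is principal of size $|Z(X_C)|-1$, and that both edges
at $\widehat X$ are good. The edge $X_{\Gamma C}\to X_\Gamma$ has a
principal center and is good by induction. So the sixth edge $X_C\to X$
is good.

Suppose $\Gamma\subset C$. The hexagon is then a square with top
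$\widehat X$. The centers of its two upper edges are the strict transform
of $C$ in $X_\Gamma$ and the preimage $V(x_{S\setminus S'},e)$ of
$\Gamma$ in $X_C$. Both are principal. Near $Z$, the model $\widehat X$
agrees with $X_\Gamma$ over $\Gamma$, and with $X_C$ elsewhere. So
$Z(\widehat X)$ is principal. By \eqref{eq:transform},
\[
|Z(\widehat X)|\le|Z(X_\Gamma)|=|Z(X)|-1,\qquad
|Z(\widehat X)|\le|Z(X_C)| .
\]
Both upper edges are therefore good by induction, and so is $X_C\to X$.

This proves Theorem \ref{thm:local}, and with it Theorem \ref{thm:hex}.
\qed

\end{document}
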